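# The Sullivan conjecture for finite categories and the homotopy types of finite monoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized Sullivan conjecture for the classifying space of an arbitrary finite category, and compute Lannes' functor $T$ on its cohomology. This gives strong restrictions on classifying spaces of finite monoids. We then prove that a space is the classifying space of a finite monoid exactly when it is the classifying space of a finite connected category in which some automorphism group surjects onto $\pi_1$. This extends Ben-Bassat's solution of Fiedorowicz's conjecture from finite complexes to finite categories. We also show that his conjecture on finite fundamental groups fails for every complex that is not simply connected. Finally, we prove that contractibility of the classifying space of a finite monoid is undecidable.

## 1. Introduction

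A category is *finite* if it has finitely many morphisms. It is *aperiodic* if every endomorphism satisfies $f^n=f^{n+1}$ for some $n$. A monoid is a category with one object.

### Previous results

McDuff [McD] showed that every connected homotopy type is $BM$ for some monoid $M$. Fiedorowicz [Fi] conjectured that $M$ can be taken finite for a finite simply connected complex. After work of Sweeney [Sw] on suspensions and of Martinian and Steinberg [MS] on Moore spaces, Ben-Bassat [BB] proved this, with $M$ aperiodic. He conjectured that every finite connected complex with finite fundamental group is also realized [BB, Conjecture 7.1].

In general $BM$ is not equivalent to a finite complex. Sweeney found a finite aperiodic monoid with $H_i=\mathbb Z$ for all $i\ge2$. This refuted Nico's conjecture that the subgroups determine the cohomology in high degrees (see [Sw]). To my knowledge, the only general restrictions known on $BM$ were those visible from the bar construction, such as finiteness of $\pi_1$ and at most exponential growth of the Betti numbers.

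Thomason's homotopy limit problem [Th2] asks when taking classifying spaces commutes with homotopy fixed points, up to completion. For $p$-groups acting on finite posets this is the generalized Sullivan conjecture, proved in [Mi, DMN, Ca, La]. Corresponding descriptions of maps out of classifying spaces of $p$-groups are known for finite groups [La] and for centric linking systems [BLO]. These results use finite decompositions or bounds on higher limits. Sweeney's example shows that higher limits over a finite category can be unbounded even when all its subgroups are trivial.

### New results

Let $p$ be a prime. Write $H^*$ for mod $p$ cohomology, $X^\wedge_p$ for Bousfield–Kan completion, and $T_V$ for Lannes' functor. For a group $P$, let $\mathcal EP$ be the contractible groupoid with object set $P$. If $P$ acts on $C$, let $C^{hP}=\mathrm{Fun}_P(\mathcal EP,C)$ be the category of equivariant functors. For the trivial action this is $\mathrm{Fun}(P,C)$.

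**Theorem A.** *Let $C$ be a finite category.*

1. *If idempotents split in $C$, then for every elementary abelian $p$-group $V$, evaluation induces an isomorphism*
$$T_VH^*(BC)\cong H^*(B\,\mathrm{Fun}(V,C)).$$
2. *If idempotents split in $C$ and a finite $p$-group $P$ acts on $C$, then*
$$B(C^{hP})^\wedge_p\longrightarrow (BC^\wedge_p)^{hP}$$
*is a weak equivalence. In particular, $\mathrm{Map}(BP,BC^\wedge_p)\simeq B\,\mathrm{Fun}(P,C)^\wedge_p$.*
3. *If $C$ is aperiodic, then $BC$ is the homotopy limit of a tower of finite complexes, and $BC\to\mathrm{Map}(BG,BC)$ is a weak equivalence for every finite group $G$.*

Splitting idempotents preserves finiteness and does not change $BC$. So the theorem applies to the classifying space of every finite monoid.

A *subgroup* of $C$ is a subsemigroup of some $C(x,x)$ that is a group. It defines a functor into the idempotent completion of $C$, and hence a restriction map in cohomology.

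**Corollary B.** *Let $C$ be a finite category.*

1. *A homogeneous class in $H^*(BC)$ is nilpotent if and only if its restriction to every elementary abelian $p$-subgroup is nilpotent.*
2. *If $C$ has no subgroup of order $p$, then $H^*(BC)$ is locally finite over the Steenrod algebra.*
3. *If $BC$ is connected, has finite fundamental group, and has only finitely many nonzero homotopy groups, then it is aspherical.*

Part 1 extends Quillen's detection theorem from finite groups to finite categories. By parts 2 and 3, no finite category realizes $\Sigma^k\mathbb{CP}^\infty$ with $k\ge0$, or $K(A,n)$ with $A\neq0$ and $n\ge2$.

In the positive direction, we determine exactly how finite monoids differ from finite categories.

**Theorem C.** *For a space $X$ the following are equivalent.*

1. *$X\simeq BM$ for a finite monoid $M$.*
2. *$X\simeq BC$ for a finite connected category $C$ with an object $c$ such that $\mathrm{Aut}(c)\to\pi_1(BC,c)$ is onto.*

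*If $C$ is aperiodic, then $M$ can be taken aperiodic. In particular, every simply connected classifying space of a finite category is that of a finite monoid.*

**Corollary D.**

1. *A finite complex is homotopy equivalent to $BM$ for a finite monoid $M$ if and only if it is simply connected.*
2. *Let $C$ be a finite connected category whose fundamental group is a finite $p$-group. Then $BC$ is realized by a finite monoid if and only if some map $BG\to BC$, with $G$ a finite group, is onto on $\pi_1$.*

The "if" direction of part 1 is Ben-Bassat's theorem. The "only if" direction disproves [BB, Conjecture 7.1].

**Theorem E.** *Let $S\subseteq\{1,2,\dots\}$ be a set for which "$n\in S$" is decidable in deterministic space $O(n)$. From a machine deciding $S$ one can construct a finite aperiodic monoid whose integral homology is free, with Poincaré series*
$$1+(t^2+t^3)\sum_{n\in S}t^n .$$
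*No algorithm decides, from the multiplication table of a finite aperiodic monoid $M$, whether $BM$ is contractible, or whether it is homotopy equivalent to a finite complex.*

Taking $S$ to be the squares gives an irrational Poincaré series. All these spaces are simply connected, so the undecidability does not come from the fundamental group.

We do not obtain an intrinsic description of all the infinite homotopy types $BC$.

## 2. Conventions and quoted results

Diagrams take values in simplicial sets, and "equivalence" means weak equivalence. A map is *$m$-connected* if, up to equivalence, it is obtained by attaching cells of dimension $>m$. Every map is $(-1)$-connected.

On a category $R$, put $h_x=R(-,x)$ and $h^x=R(x,-)$. For a presheaf $F$ and a covariant functor $F'$, the bar construction $B(F,R,F')$ preserves equivalences, monomorphisms and colimits in each variable. It satisfies
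$$B(F,R,h^x)\simeq F(x),\qquad B(h_x,R,F')\simeq F'(x).$$
Taking one variable to be $*$ gives the homotopy colimit of the other. Call a diagram *aspherical* if its homotopy colimit is contractible. Representable functors are aspherical.

We use Thomason's theorem that Grothendieck constructions model homotopy colimits [Th1], and the following results.

**(Q)** Quillen's Theorem A [Qu]. A functor $\phi:C\to D$ induces an equivalence if all $D(\phi-,d)$ are aspherical, or if all $D(d,\phi-)$ are. This applies when $C\subseteq D$ is full and every object of $D$ is a retract of an object of $C$.

**(S)** For a simplicial set $Y$ of dimension $\le n$, the last vertex map $B(\Delta_{\le n}\downarrow Y)\to Y$ is a natural equivalence [BB, Lemma 2.6]. Hence a presheaf on $C$ of simplicial sets of dimension $\le n$ has the same homotopy colimit as the corresponding presheaf of sets on $C\times\Delta_{\le n}$. The same holds for covariant functors, with $C\times\Delta_{\le n}^{op}$.

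**(M)** Miller's theorem [Mi]. If $G$ is a finite group and $X$ is a finite complex, then $X\to\mathrm{Map}(BG,X)$ is an equivalence.

Let $V$ be an elementary abelian $p$-group. The functor $T_V$ is left adjoint to $H^*(BV)\otimes-$ on unstable modules. Call a map $BV\times Y\to X$ a *$T$-map* if the induced map $T_VH^*X\to H^*Y$ is an isomorphism. Write $C^V=\mathrm{Fun}(V,C)$. Call $C$ *good* if evaluation $BV\times BC^V\to BC$ is a $T$-map for all $V$.

**(T1)** $T_V$ is exact and commutes with suspensions and colimits. Finite groupoids are good [La, Sc].

**(T2)** If $BV\times Y\to X$ is a $T$-map and $H^*X$, $H^*Y$ have finite type, then $Y^\wedge_p\to\mathrm{Map}(BV,X^\wedge_p)$ is an equivalence [La, Théorème 3.3.2].

**(T3)** For an unstable algebra $K$, maps of unstable algebras $K\to H^*BV$ correspond to algebra maps $(T_VK)^0\to\mathbb F_p$. A homogeneous element killed by all such maps, for all $V$, is nilpotent. If the canonical map $T_{\mathbb Z/p}K\to K$ is an isomorphism, then $K$ is locally finite. See [HLS] and [Sc, Chapters 3 and 6].

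By (T1), Mayer–Vietoris and the five lemma, a homotopy pushout of $T$-maps is a $T$-map.

## 3. Categories with images

Say that a finite category *has images* if it carries an orthogonal factorization system $(\mathcal E,\mathcal M)$ in which $\mathcal E$ consists of epimorphisms and $\mathcal M$ of monomorphisms.

This property passes to opposites and finite products. It also passes to the category of elements of a covariant or contravariant functor to finite sets. There one takes the preimages of $\mathcal E$ and $\mathcal M$; factorizations and diagonal fillers lift uniquely.

**Proposition 3.1.** *A finite category $R$ with images is good. If it is also aperiodic, then $BR$ is equivalent to a finite complex.*

*Proof. Step 1.* We first prove both conclusions for a finite category $E$ all of whose endomorphisms are invertible. The decomposition we use is essentially Słomińska's [Sł].

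Number the isomorphism classes of $E$ so as to obtain a functor $\pi:E\to[d]$ that sends only isomorphisms to identities. For nonempty $S\subseteq[d]$, let $E_S$ be the groupoid of sections $\sigma:S\to E$ of $\pi$. These form a diagram under restriction. Its Grothendieck construction has a functor $\phi$ to $E$, given by $\phi(S,\sigma)=\sigma(\min S)$.

In $x\downarrow\phi$, consider the full subcategory where $\min S=\pi(x)$. It has the terminal object $(\{\pi(x)\},x,\mathrm{id})$. Its inclusion has a right adjoint, which prepends $x$ to $\sigma$ when $\pi(x)<\min S$. So $x\downarrow\phi$ is contractible, and (Q) gives
$$\operatorname{hocolim}_S BE_S\simeq BE .$$

The same argument applies to the composite $E^V\to E\to[d]$. We have $(E^V)_S=(E_S)^V$, compatibly with evaluation. A homotopy colimit over a finite poset is built by finitely many homotopy pushouts, so $E$ is good by (T1). If $E$ is aperiodic, each $BE_S$ is equivalent to a finite set, so $BE$ is equivalent to a finite complex.

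*Step 2.* Let $\mathrm{Sub}(x)$ be the finite poset of $\mathcal M$-subobjects of $x\in R$. Taking images makes it a covariant functor of $x$. Let $R_n$ be the category of elements of the functor
$$x\longmapsto\{a_0\le\dots\le a_n\text{ in }\mathrm{Sub}(x)\}.$$
Let $E_n\subseteq R_n$ be the full subcategory where $a_n$ is all of $x$.

The morphisms of $E_n$ lie over $\mathcal E$. In a finite category an epic endomorphism is invertible, so Step 1 applies to $E_n$. The inclusion $E_n\subseteq R_n$ has the right adjoint $(x,a_\bullet)\mapsto(a_n,a_\bullet)$, and this adjunction persists after applying $(-)^V$. Hence both conclusions hold for $R_n$.

*Step 3.* The $R_n$ form a simplicial category. Each $\mathrm{Sub}(x)$ has a largest element, so projection gives an equivalence
$$|n\mapsto BR_n|=\operatorname{hocolim}_{x\in R}B\,\mathrm{Sub}(x)\longrightarrow BR .$$
Likewise $|n\mapsto B(R_n)^V|$ is the homotopy colimit over $R^V$ of the posets of $V$-fixed subobjects. These also have largest elements, so the projection to $BR^V$ is an equivalence. Both projections commute with evaluation.

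Both simplicial spaces are $d$-skeletal, where $d$ bounds the dimensions of the posets $\mathrm{Sub}(x)$. The realization of a $d$-skeletal simplicial space $X_\bullet$ is built naturally from $X_0,\dots,X_d$ by finitely many homotopy pushouts. To see this, use the skeletal filtration. The $n$th latching object is a union of $n$ copies of $X_{n-1}$, whose $j$-fold intersections are copies of $X_{n-j}$. Both conclusions for $R$ follow. ∎

## 4. Proof of Theorem A

We approximate an arbitrary finite category by a tower of categories with images.

### 4.1 The tower

An *ideal* of $R$ is a set $I$ of morphisms closed under composition on either side with arbitrary morphisms. For odd $n$, define a category $W_n(R,I)$. Its objects are the chains
$$x_0\xrightarrow{f_1}x_1\xrightarrow{f_2}\cdots\xrightarrow{f_n}x_n,\qquad f_i\in I .$$
A morphism $(x,f)\to(x',f')$ consists of arrows of $R$, namely $u_i:x_i\to x_i'$ for odd $i$ and $u_i:x_i'\to x_i$ for even $i$, such that
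$$f_i'=u_if_iu_{i-1}\quad(i\text{ odd}),\qquad f_i=u_if_i'u_{i-1}\quad(i\text{ even}).$$
Write $W_n(R)$ when $I$ consists of all morphisms. We record four properties.

**(W1)** *If $R$ has images, or is aperiodic, then the same is true of $W_n(R,I)$.*

Start from the product $R^{op}\times R\times\dots\times R^{op}\times R$. Take the category of elements of the covariant functor $\prod_{i\text{ odd}}I(x_{i-1},x_i)$. Over it, take the category of elements of the contravariant functor $\prod_{i\text{ even}}I(x_{i-1},x_i)$. The result is $W_n(R,I)$, and its projection to the product is faithful.

**(W2)** *Composing consecutive triples of arrows defines a functor $W_{3n}(R,I)\to W_n(R,I)$.*

For the first triple,
$$f_3'f_2'f_1'=u_3f_3(u_2f_2'u_1)f_1u_0=u_3f_3f_2f_1u_0 .$$
The other odd triples are the same, and the even triples are symmetric. We obtain a tower $W_{3^j}(R,I)$, compatible with the functors $(x,f)\mapsto x_n$ to $R$.

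**(W3)** *There is a natural isomorphism $W_n(R,I)^V\cong W_n(R^V,I^V)$, where $I^V$ consists of the equivariant arrows whose underlying arrow lies in $I$.*

Invert the action on the even-numbered objects. The defining equations then say that each $f_i$ is equivariant.

**(W4)** *For a presheaf $F$ on $R$, put $(\Phi F)(x)=B(F,R,I(x,-))$. After geometric realization there is a homeomorphism, natural in $(R,I)$,*
$$BW_n(R,I)\cong\operatorname{hocolim}_R\Phi^n(*).$$

A $k$-simplex of the nerve consists of a chain of length $k$ for each $i$, running backwards for even $i$, together with the initial value of $f_i$ for odd $i$ and its final value for even $i$. This is one composable string, made of $n+1$ blocks joined by $n$ arrows of $I$. The right side is the realization of the $(n+1)$-fold simplicial set of all such strings. The nerve is the diagonal of this multisimplicial set after reversing the even-numbered directions. Reversal does not change the realization.

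For a full subcategory $C\subseteq R$, let $\langle C\rangle$ be the ideal of arrows that factor through an object of $C$.

**Lemma 4.1.** *The map $BW_n(C)\to BC$ is an equivalence, and $BW_n(C)\to BW_n(R,\langle C\rangle)$ is $(n-1)$-connected.*

*Proof.* Put $I=\langle C\rangle$. We first show that $\Phi$ raises connectivity. Let $u:F\to F'$ be a map of presheaves that is an equivalence on $C$ and is $m$-connected at every object of $R$. We claim that $\Phi u$ is an equivalence on $C$ and is $(m+1)$-connected everywhere.

For $c\in C$ we have $I(c,-)=h^c$, so $(\Phi u)(c)\simeq u(c)$.

For any $x$, the functor $I(x,-)$ is a quotient of a coproduct of functors $h^c$ with $c\in C$. Apply the small object argument to this surjection. It gives a cellular replacement of $I(x,-)$ whose $0$-cells are these $h^c$ and whose other cells are $h^y\times\Delta^j$ with $j\ge1$. Therefore $(\Phi u)(x)$ is a composite of homotopy cobase changes of two kinds of maps:

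- the equivalences $u(c)$;
- the pushout products of $u(y)$ with $\partial\Delta^j\subset\Delta^j$ for $j\ge1$, which are $(m+j)$-connected.

This proves the claim.

Let $F_0(x)=B(x\downarrow C)$. The map $F_0\to*$ is an equivalence on $C$. Applying the claim $n$ times, starting from $m=-1$, shows that the right vertical map in the following square is $(n-1)$-connected:
$$\begin{array}{ccc}
\operatorname{hocolim}_C\Phi_C^n(F_0|_C)&\longrightarrow&\operatorname{hocolim}_R\Phi^nF_0\\
\downarrow&&\downarrow\\
BW_n(C)&\longrightarrow&BW_n(R,I).
\end{array}$$
Here $\Phi_C$ is the operator for $C$ and the ideal of all its morphisms. The left vertical map is an equivalence.

In simplicial degree $k$, the presheaf $F_0$ is $\coprod_{c_0\to\dots\to c_k}h_{c_0}$, the coproduct being over chains in $C$. For $c\in C$ we have $\Phi h_c\simeq I(-,c)=h_c$. So for every $r\ge0$ the projection $\operatorname{hocolim}_R\Phi^rF_0\to BC$ is an equivalence. The same holds with $C$ in place of $R$.

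Thus the top map is an equivalence, and the bottom map is $(n-1)$-connected. Finally, $\Phi_C(*)=F_0|_C$. So $BW_n(C)\to BC$ is the projection just considered, with $R=C$ and $r=n-1$. ∎

### 4.2 Adjoining images

Let $C$ be finite. Following Freyd's construction [Fr], let $R$ have one object for each arrow $f:a\to b$ of $C$, namely the presheaf
$$\operatorname{im}f=\operatorname{im}(h_a\to h_b).$$
The morphisms of $R$ are all maps of presheaves. Then $R$ is finite, and $C$ is the full subcategory corresponding to the identity arrows.

The image of a map between two such presheaves is a quotient of a representable and a subobject of a representable. So it is again an object of $R$. Surjections and injections therefore make $R$ a category with images.

Every endomorphism of $\operatorname{im}f$ lifts to an endomorphism of $h_a$. Hence $R$ is aperiodic if $C$ is.

Put $I=\langle C\rangle$ and consider the towers
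$$C\longleftarrow W_{3^j}(C)\longrightarrow W_{3^j}(R,I).\tag{1}$$

*Proof of Theorem A(3).* By Lemma 4.1, the left maps in (1) are equivalences on classifying spaces, and the connectivity of the right maps tends to infinity. So
$$BC\simeq\operatorname{holim}_jBW_{3^j}(R,I).$$
By (W1) and Proposition 3.1, every term is equivalent to a finite complex. The conclusion of (M) is preserved by homotopy limits. ∎

### 4.3 Convergence of the fixed points

Assume now that idempotents split in $C$. In $R^V$ there are two ideals, $J=\langle C^V\rangle\subseteq I^V$. They can differ, because an equivariant arrow may factor through $C$ without doing so equivariantly.

**Lemma 4.2.** *Every sufficiently long composite of arrows of $I^V$ lies in $J$.*

*Proof.* First let $e\in I^V$ be idempotent. In $R$, write $e=ab$ through an object $c\in C$. Then $bea$ is an idempotent of $c$. So $bea=iq$ with $qi=1_{c'}$ for some $c'\in C$. We have
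$$(eai)(qbe)=e,\qquad(qbe)(eai)=1_{c'}.$$
Thus $e$ splits through $c'$. Since $e$ commutes with $V$, its image $c'$ inherits an action for which both splitting maps are equivariant. Hence $e\in J$.

Now consider a composite $f_N\cdots f_1$ of arrows of $I^V$, where $N$ exceeds the number of morphisms of $R^V$. Two partial composites coincide. So $g=hg$, where $g=f_k\cdots f_1$ and $h=f_l\cdots f_{k+1}\in I^V$ for some $k<l$. Some power $e$ of $h$ is idempotent. Then $g=eg\in J$, and so the whole composite lies in $J$. ∎

*Proof of Theorem A(1).* By Lemma 4.2 there is an $s$ such that, for every $j$, the tower map factors as
$$W_{3^{j+s}}(R^V,I^V)\longrightarrow W_{3^j}(R^V,J)\subseteq W_{3^j}(R^V,I^V).$$
So the towers for $I^V$ and $J$ are interleaved, and their cohomologies have the same colimit.

Use (W3), and apply Lemma 4.1 to the full subcategory $C^V\subseteq R^V$. It follows that (1) induces an isomorphism
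$$H^*BC^V\cong\operatorname{colim}_jH^*B\big(W_{3^j}(R,I)^V\big).$$
By Lemma 4.1 for $C\subseteq R$, and since $T_V$ preserves colimits, (1) also induces an isomorphism
$$T_VH^*BC\cong\operatorname{colim}_jT_VH^*BW_{3^j}(R,I).$$
Evaluation is natural, and every $W_{3^j}(R,I)$ is good by (W1) and Proposition 3.1. Hence $C$ is good. ∎

### 4.4 Actions of $p$-groups

*Proof of Theorem A(2).* By part 1 and (T2), there is a natural equivalence
$$B(D^V)^\wedge_p\simeq\mathrm{Map}(BV,BD^\wedge_p)\tag{2}$$
for every finite category $D$ in which idempotents split.

Suppose first that $P=V=\mathbb Z/p$. Put $D=(\mathcal EV\times C)/V$. It is finite, its idempotents split, and $BD\to BV$ is the Borel construction.

We have $BD^\wedge_p\simeq EV\times_VBC^\wedge_p$ over $BV$. For a free orbit of components of $BC$ this is immediate. For a fixed component it is the fibre lemma [BK, II.5.1], which applies because a $p$-group acts nilpotently on mod $p$ homology. Therefore $(BC^\wedge_p)^{hV}$ is the homotopy fibre, over the identity, of
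$$\mathrm{Map}(BV,BD^\wedge_p)\to\mathrm{Map}(BV,BV).$$

By (2), this map is the completion of $B(D^V)\to B(V^V)$. The part of $D^V$ lying over the component of $\mathrm{id}_V$ has as objects the sections $\rho$ of $D\to V$. Every morphism out of $\rho$ is uniquely a morphism over the identity element composed with some $\rho(v)$. So this part is $C^{hV}\times V$, and it projects to $V$. The homotopy fibre is thus $B(C^{hV})^\wedge_p$, as required.

For general $P$, use induction on its order. Choose a normal subgroup $P_0$ with $V=P/P_0\cong\mathbb Z/p$, and put $C'=\mathrm{Fun}_{P_0}(\mathcal EP,C)$. This category is finite and equivalent to $C^{hP_0}$. Its idempotents split, and $V$ acts on it. Also
$$(C')^{hV}=\mathrm{Fun}_P(\mathcal EV\times\mathcal EP,C)\simeq C^{hP}.$$
By induction, the $V$-equivariant map $(BC')^\wedge_p\to\mathrm{Map}_{P_0}(EP,BC^\wedge_p)$ is an equivalence. Take homotopy fixed points under $V$ and apply the first case to $C'$. ∎

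### 4.5 Proof of Corollary B

We may assume that idempotents split in $C$.

(1) By Theorem A(1) and (T3), every map of unstable algebras $H^*BC\to H^*BV$ is induced by a functor $V\to C$. Such a functor factors through an elementary abelian subgroup, and there are only finitely many subgroups. So if all restrictions of a class are nilpotent, some power of it is killed by all these maps. That power is nilpotent by (T3). The converse is clear.

(2) Here $C^V=C$. Apply Theorem A(1) and (T3).

(3) The universal cover $X$ of $BC$ is again the classifying space of a finite category. By part 1, $H^*X$ modulo nilpotents embeds in a finite product of finitely generated polynomial rings. So it has finite transcendence degree.

We use Grodal's theorem [Gr] in the simply connected case. It says that a space of finite type with finitely many nonzero homotopy groups, whose mod $p$ cohomology has finite transcendence degree, is mod $p$ equivalent to the classifying space of a $p$-toral group. Since $H^1X=0$, that group is a torus, possibly trivial.

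So for every $p$, the ring $H^*(X;\mathbb F_p)$ is polynomial on $r_p$ generators of degree $2$. It is concentrated in even degrees, so the integral homology of $X$ is torsion free and $r_p=r$ is independent of $p$. For large $p$, part 1 says that all classes of positive degree are nilpotent. Hence $r=0$, and $X$ is contractible. ∎

## 5. Proof of Theorem C

Suppose $M$ is a finite monoid, and let $e$ be an idempotent in its minimal ideal. Then $eMe$ is a group. It is the automorphism group of $e$ in the idempotent completion of $M$. The group $\pi_1BM$ is the universal group of $M$, in which $m$ and $eme$ have the same image. So $eMe$ surjects onto $\pi_1BM$. This proves (1)⇒(2).

Conversely, let $C$ and $c$ be as in (2), and put $G=\mathrm{Aut}(c)$. We modify $C$ in four steps, preserving finiteness, aperiodicity and homotopy type. The use of truncated simplex categories, and the idea of freely adjoining retractions, come from [BB].

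### Step 1. An object that maps to every object

*We may assume that $C$ has an object $z$ such that:*

- *$C(z,z)=G$, and this group surjects onto $\pi_1BC$;*
- *no other object maps to $z$;*
- *every $C(z,x)$ is a nonempty free right $G$-set.*

First replace $C$ by the Grothendieck construction of $C\leftarrow G\xrightarrow{=}G$, and replace $c$ by the object of the right-hand copy of $G$. The only arrows out of $c$ are now its automorphisms. So $G$ acts freely on $h^c$.

Choose a spanning tree $\Gamma$ in the underlying graph of $C$. Starting from $\coprod_xh^x$, attach for each edge $u:x\to y$ of $\Gamma$ a cylinder $h^y\times\Delta^1$. Glue its ends by $\mathrm{id}:h^y\to h^y$ and $u^*:h^y\to h^x$. The resulting functor $F_\Gamma$ has homotopy colimit $\Gamma$, so it is aspherical.

Using the action map $h^c\times G\to h^c$, form
$$F=h^c\cup_{h^c\times G}(F_\Gamma\times G).$$
Its values are nonempty finite simplicial sets of dimension $\le1$ with free $G$-actions. Its homotopy colimit is the homotopy pushout of $*\leftarrow G\xrightarrow{=}G$, with $G$ regarded as a set. So $F$ is aspherical.

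Adjoin to $C\times\Delta_{\le1}^{op}$ an object $z$ with endomorphism monoid $G$, with
$$\mathrm{Hom}(z,(x,[k]))=F(x)_k,$$
and with no arrows from other objects. By (S) and (Q), the classifying space is still $BC$. The arrow $z\to(c,[0])$ given by $1_c$ intertwines the two copies of $G$, so $G$ still surjects onto $\pi_1$. Rename the new category $C$.

### Step 2. A finite aspherical presheaf

**Lemma 5.1.** *There is an aspherical presheaf $K$ of nonempty finite simplicial sets on $C$ that contains $h_z$ and satisfies $K(z)_0=h_z(z)$.*

*Proof.* Choose a Kan fibration $E\to BC$ with $E$ contractible. The presheaf
$$x\longmapsto B(x\downarrow C)\times_{BC}E$$
has homotopy colimit equivalent to $E$, so it is aspherical. Let $\Omega$ be an injectively fibrant replacement. Its values are Kan complexes, and maps into it have the homotopy extension property for all monomorphisms.

Each $\Omega(x)$ is equivalent to the loop space of $BC$. The group $G$ acts transitively on $\pi_0\Omega(z)$. Since $\pi_1BC$ is finite, the universal cover of $BC$ has finite skeleta. By Serre's finiteness theorem, each $\Omega(x)$ therefore has finitely many components, all with finitely generated abelian homotopy groups.

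*The vertices.* Choose a map $h_z\to\Omega$. It is onto $\pi_0\Omega(z)$. Choose also a finite coproduct $A$ of representables with a map $A\to\Omega$ that is onto $\pi_0$ at every object.

Let $A'\subseteq A$ be the subpresheaf equal to $A(z)$ at $z$ and empty elsewhere. By Step 1, $A'$ is a finite coproduct of copies of $h_z$. So there is a map $A'\to h_z$ that commutes up to homotopy with the maps to $\Omega$. By homotopy extension, we may change $A\to\Omega$ so that it commutes strictly.

Put $K=h_z\cup_{A'}A$. Then $K(z)=h_z(z)$, and $K\to\Omega$ is onto $\pi_0$ at every object. Moreover $\operatorname{hocolim}K$ is equivalent to a finite graph. We will enlarge $K$ without adding vertices.

*Attaching cells.* Attaching $h_x\times\Delta^k$ along a map $\partial\Delta^k\to K(x)$, with $k\ge1$, adds no vertices. It attaches one $k$-cell to $\operatorname{hocolim}K$, and finitely many $k$-cells to each $K(y)$.

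Any homotopy class of attaching maps can be used. Indeed, attaching $h_x\times\Delta^j$ along a horn, with $j\ge2$, adds no vertices and changes no homotopy types, and the map to $\Omega$ extends over it. Repeatedly filling all such horns would make $K(x)$ a Kan complex. So finitely many fillings suffice to represent a given class by a simplicial map $\partial\Delta^k\to K(x)$.

Attach finitely many $1$-cells over $\Omega$ to make every $K(x)\to\Omega(x)$ $1$-connected. Then attach finitely many $2$-cells over $\Omega$ to make these maps $2$-connected. This is possible because the components of $\Omega(x)$ have finitely presented $\pi_1$ and finitely generated $\pi_2$.

Now $Y=\operatorname{hocolim}K$ is equivalent to a finite $2$-complex, and it has a $2$-connected map to a contractible space. So $Y$ is simply connected, and $H_2(Y;\mathbb Z)$ is free of finite rank.

*Killing $H_2$.* The pairs $(\Omega(x),K(x))$ have no integral homology below degree $3$. The homology spectral sequence of a homotopy colimit gives
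$$H_2(Y)\cong H_3(\operatorname{hocolim}\Omega,Y)\cong\operatorname{colim}_{x\in C^{op}}H_3(\Omega(x),K(x)).$$
Since $z$ maps to every object, the term at $z$ surjects onto this colimit. Since $G$ permutes the components of $\Omega(z)$ transitively, the summand belonging to one component already surjects.

By the relative Hurewicz theorem, every element of $H_2(Y)$ is therefore represented by a map $S^2\to K(z)$. Attach $3$-cells at $z$ along representatives of a basis. The homotopy colimit becomes simply connected and acyclic, hence contractible. ∎

Choose $n$ bounding the dimensions of the $K(x)$. Put $D=C\times\Delta_{\le n}$, and write $z$ for the object $(z,[0])$. Then $BD\simeq BC$, $D(z,z)=G$, and $z$ maps to every object of $D$. By (S), $K$ is an aspherical presheaf of nonempty finite *sets* on $D$, with
$$h_z\subseteq K,\qquad K(z)=h_z(z).$$

### Step 3. Arrows back to $z$

Define a *$K$-algebra* to be a presheaf of sets $A$ on $D$, together with a chosen extension to $K$ of every map $h_z\to A$. For any presheaf $A$, put
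$$A^+=A\cup_{A(z)\times h_z}\big(A(z)\times K\big).$$
Since $K(z)=h_z(z)$, we have $A^+(z)=A(z)$. So $A^+$ is a $K$-algebra, and it is the free $K$-algebra on $A$.

Let $D^+$ have the same objects as $D$, with
$$D^+(x,y)=\mathrm{Hom}_{K\text{-alg}}(h_x^+,h_y^+)=h_y^+(x).$$
This is a finite category. The monomorphism $h_z\to K$ induces an equivalence of homotopy colimits, so each $h_y^+$ is aspherical. By (Q), the functor $D\to D^+$ induces an equivalence.

We have $D^+(z,z)=G$ and $D^+(z,x)\ne\emptyset$. Also $D^+(x,z)\neq\emptyset$, because $K(x)\ne\emptyset$. Since $G$ is a group, $z$ is a retract of every object of $D^+$.

Every new arrow factors through $z$. The identity
$$(ab)^{m+1}=a(ba)^mb\tag{3}$$
shows that $D^+$ is aperiodic if $D$ is.

### Step 4. One object

In $D^+$, choose $s_x:z\to x$ and $r_x:x\to z$ with $r_xs_x=1$. Let $U$ be the presheaf on $D^+$ obtained by gluing all the $h_x$ along the monomorphisms $s_x:h_z\to h_x$.

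It is an iterated homotopy pushout of aspherical presheaves, so it is aspherical. It retracts onto each $h_x$: use the identity on $h_x$, and $s_xr_y$ on $h_y$ for $y\neq x$.

Let $M$ consist of $1_U$ and the endomorphisms of $U$ that factor through a representable. This is a finite monoid. By (3), it is aperiodic if $D^+$ is.

Let $D^{++}$ be the category whose objects are $U$ and the representables. Its morphisms are all maps of presheaves, except that the endomorphisms of $U$ are restricted to $M$. Since $U$ is aspherical, (Q) gives $BD^+\simeq BD^{++}$. Since every object is a retract of $U$, (Q) gives $BM\simeq BD^{++}$. Hence $BM\simeq BC$. ∎

### Proof of Corollary D

(1) A finite complex is equivalent to the classifying space of a finite poset. If it is simply connected, Theorem C applies.

Conversely, suppose $BM$ is equivalent to a finite complex. Theorem C gives a finite group $G$ and a map $BG\to BM$ that is onto on $\pi_1$. By (M) this map is null-homotopic. So $\pi_1BM=1$.

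(2) Necessity follows from Theorem C. For sufficiency, assume that idempotents split in $C$, and put $\pi=\pi_1BC$. Restrict the given map to a Sylow $p$-subgroup $P$ of $G$. It is still onto $\pi$.

By Theorem A(2), the composite $BP\to BC^\wedge_p$ is homotopic to the map induced by a functor $\rho:P\to C$. Compose with $BC^\wedge_p\to B\pi^\wedge_p\simeq B\pi$. This shows that $\rho$ is also onto $\pi$, so Theorem C applies. ∎

## 6. Proof of Theorem E

We build a monoid whose homology counts the periodic orbits of a machine. Anick [An] obtained undecidability results for Hilbert series and loop space homology by encoding Diophantine equations. Our encoding is different.

### 6.1 Machines

A *machine* consists of:

- a finite alphabet $\Sigma$;
- a finite set of states $Q=Q_\rightarrow\sqcup Q_\leftarrow$;
- a partial function $\delta:Q\times\Sigma\to Q\times\Sigma$;
- a partial function $\beta:Q\to Q$ that reverses directions.

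A *configuration of length $n$* is a word $uqv$ with $q\in Q$, $u,v\in\Sigma^*$ and $|uv|=n$. Put $\langle q,b\rangle=bq$ for $q\in Q_\rightarrow$, and $\langle q,b\rangle=qb$ for $q\in Q_\leftarrow$. The partial function "next" is defined by
$$\begin{array}{lll}
q\in Q_\rightarrow:& uqbv\mapsto u\langle\delta(q,b)\rangle v,& uq\mapsto u\,\beta(q),\\
q\in Q_\leftarrow:& uaqv\mapsto u\langle\delta(q,a)\rangle v,& qv\mapsto\beta(q)\,v.
\end{array}$$
This is a deterministic Turing machine on a tape of fixed length, which can bounce off the ends. Let $c_n$ be its number of periodic orbits on configurations of length $n$.

**Proposition 6.1.** *From a machine one can construct a finite aperiodic monoid $M$ whose integral homology is free, with Poincaré series $1+(t^2+t^3)\sum_{n\ge0}c_nt^n$.*

*Proof.* Take two copies $\Sigma_\ell,\Sigma_r$ of $\Sigma$, and put
$$N=\{1,0,\ell,r\}\sqcup L,\qquad L=\Sigma_\ell\sqcup\Sigma_r\sqcup Q\sqcup(Q\times\Sigma).$$
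Here $1$ is an identity, $0$ is a zero, and $\ell,r$ are idempotents with $\ell r=r\ell=0$. We require
$$\Sigma_\ell\subseteq\ell N\ell,\qquad \Sigma_r\subseteq rNr,\qquad Q\sqcup(Q\times\Sigma)\subseteq\ell Nr.$$

We also define a pointed right $N$-set and a pointed left $N$-set,
$$X=\{0,x\}\sqcup\{x_q:q\in Q_\rightarrow\},\qquad Y=\{0,y\}\sqcup\{y_q:q\in Q_\leftarrow\}.$$
The zero of $N$ sends everything to the base point $0$, and
$$x=x\ell,\qquad x_q=x_qr,\qquad y=ry,\qquad y_q=\ell y_q.$$

All products in $L\cdot L$, $X\cdot L$ and $L\cdot Y$ are $0$, except for those in the following table. Here $a\in\Sigma_\ell$ and $b\in\Sigma_r$, and an undefined value means $0$.

| | $a\cdot q$ | $q\cdot b$ | $x\cdot q$ | $q\cdot y$ |
|---|---|---|---|---|
| $q\in Q_\rightarrow$ | $(q,a)$ | $\delta(q,b)$ | $x_q$ | $y_{\beta(q)}$ |
| $q\in Q_\leftarrow$ | $\delta(q,a)$ | $(q,b)$ | $x_{\beta(q)}$ | $y_q$ |

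These products respect $\ell$ and $r$. Every product in $LLL$, $XLL$ or $LLY$ is $0$ with either bracketing. So associativity holds.

Let $M=N\sqcup(Y\times X)$, with
$$\nu(\eta,\xi)=(\nu\eta,\xi),\qquad(\eta,\xi)\nu=(\eta,\xi\nu),\qquad(\eta,\xi)(\eta',\xi')=(\eta,\xi')$$
for $\nu\in N$. This is a finite aperiodic monoid.

*Reduction to $N$.* Let $A=\mathbb ZM$ and $e=(0,0)$. The modules $Ae\cong\mathbb ZY$ and $eA\cong\mathbb ZX$ are projective. Let $\tilde Y$ and $\tilde X$ be their augmentation kernels. Both are killed by the ideal $J=\mathbb Z[Y\times X]$. Shift dimensions twice, using $e\tilde Y=0$ for the case $i=0$. This gives
$$H_{i+2}(BM;\mathbb Z)=\mathrm{Tor}^A_{i+2}(\mathbb Z,\mathbb Z)\cong\mathrm{Tor}^A_i(\tilde X,\tilde Y)\qquad(i\ge0).$$

As a left module, $J$ is a sum of copies of $Ae$. So it is projective, and $\tilde X\otimes_AJ=0$. Hence $\mathrm{Tor}^A_{>0}(\tilde X,A/J)=0$, and the groups above can be computed over $A/J=\mathbb ZN$.

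Both modules belong to the direct factor $\Lambda$ of $\mathbb ZN$ obtained by killing the zero element of $N$ and setting $1=\ell+r$. We may therefore use the normalized bar complex of $\Lambda$ relative to $\mathbb Z\ell\times\mathbb Zr$.

*The bar complex.* Its basis consists of words $\xi|t_1|\cdots|t_k|\eta$, of degree $k$, with $t_i\in L$, with $\xi\in X$ and $\eta\in Y$ nonzero, and with adjacent idempotents matching. Since $rN\ell=0$, there are two kinds of words. Below, $u$ and $v$ stand for strings of letters from $\Sigma_\ell$ and $\Sigma_r$ respectively.

- The words $x|u|q|v|y$ correspond to the configurations $uqv$. A configuration of length $n$ has degree $n+1$.
- The words $x|u|(q,b)|v|y$, $\;x_q|v|y$ and $x|u|y_q$ correspond to the configurations $u\langle q,b\rangle v$, $qv$ and $uq$. Every configuration occurs exactly once in this list. A configuration of length $n$ has degree $n$.

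Words of the second kind have zero boundary. For a word of the first kind, only the two faces adjacent to $q$ can be nonzero. By the table, the boundary of the word for a configuration $\kappa$ is
$$\pm(\kappa-\mathrm{next}(\kappa)),$$
written in words of the second kind.

Consider the graph whose vertices are the configurations of length $n$ and one halting vertex. It has one edge from each configuration to its successor, or to the halting vertex if there is no successor. Up to signs and a shift by $n$, the length $n$ summand of the bar complex is the cellular complex of this graph relative to the halting vertex.

The component of the halting vertex is a tree. Every other component contains exactly one cycle, which is a periodic orbit. So this summand has homology $\mathbb Z^{c_n}$ in each of the degrees $n$ and $n+1$.

Finally, $BM$ is simply connected, because an aperiodic monoid has trivial universal group. ∎

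### 6.2 Controlling the periodic orbits

The number $c_n$ counts all periodic orbits, including any that consist of meaningless configurations. The next lemma excludes those.

**Lemma 6.2.** *For $S$ as in Theorem E, one can construct a machine with $c_n=1$ for $n\in S$ and $c_n=0$ otherwise.*

*Proof.* By tape compression, there is a deterministic linear bounded automaton $\mu$ that accepts the blank tape of $n$ cells exactly when $n\in S$.

Our machine has two tracks. The first holds a purported configuration of $\mu$. The second holds a counter in base $B$, where $B^n$ is at least the number of configurations of $\mu$ on $n$ cells. Every word on the second track is a valid counter value.

The machine changes direction only at the ends of the tape. It halts if a sweep meets no cell, so $c_0=0$. It works in rounds, each consisting of a fixed number of sweeps. The state records the number of the current sweep. Each round ends at the left end, in one fixed state.

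A round does the following.

1. It performs one step of $\mu$ on the first track. Halted configurations are left unchanged, and the effect on ill-formed tracks is irrelevant.
2. It increments the counter.
3. If the counter overflows, it inspects the first track. If no accepting state appears there, the machine halts. Otherwise it resets the first track to the initial configuration of $\mu$ and the counter to zero.

Let $\kappa_n$ be the configuration at the end of a round in which a reset occurs.

From any configuration of length $n\ge1$, the machine halts or reaches the end of a round. After that it halts or overflows within $B^n$ rounds. So every periodic orbit passes through $\kappa_n$. Starting from $\kappa_n$, the machine correctly simulates $B^n$ steps of $\mu$. It therefore returns to $\kappa_n$ exactly when $n\in S$. ∎

*Proof of Theorem E.* Proposition 6.1 and Lemma 6.2 give the first assertion, and both constructions are effective.

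Given a Turing machine $\tau$, let $S$ be the set of $n\geq 1$ such that $\tau$ halts on blank input using at most $n$ cells. A linear space machine deciding $S$ can be computed from $\tau$. Let $M$ be the resulting monoid.

If $\tau$ does not halt, then $S$ is empty. So $BM$ is simply connected and acyclic, hence contractible. If $\tau$ halts, then $S$ is cofinite, and $BM$ has nonzero homology in infinitely many degrees. An algorithm for either question in the theorem would therefore solve the halting problem. ∎
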